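\documentclass[oneside]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{co}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Aone}{{\mathbb{A}^1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\KMW}{\mathrm{K}^{\mathrm{MW}}}
\newcommand{\KM}{\mathrm{K}^{\mathrm{M}}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\HC}{\mathrm{H}^{\mathrm{c}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ssp}{\Sigma^\infty}
\newcommand{\g}{\mathfrak{g}}

\begin{document}
\title{Exponents of Spheres in $\Aone$--Algebraic Topology}
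\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F42, 55Q40; Secondary 55P35, 55Q25, 19D45.}

\begin{abstract}
We prove motivic analogues of the exponent theorems of James and of Cohen, Moore and Neisendorfer. Over an algebraically closed field of characteristic $0$, and for $p \geq 5$, the least power of $p$ that annihilates the $p$-primary torsion of all the sheaves $\pi_i^{\Aone}(\A^{n+1} - 0)$ with $i \geq 2n+1$ is $p^n$. At the primes $2$ and $3$ we obtain the bounds $4^n$ and $27^n$. For the $n$-fold contractions of these sheaves, the same results hold over every field of characteristic $0$ containing $\sqrt{-1}$. The proof uses the simplicial EHP sequence to construct an integral equivalence between the $\Gm$-loop space of $\A^{n+1}-0$ and the James construction on $(\PP^1)^{\wedge n}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

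The homotopy groups of spheres are known only in a range, but their torsion obeys bounds that hold in all degrees. James \cite{James} deduced from the EHP sequence that $4^n$ annihilates the $2$-primary torsion of $\pi_*(S^{2n+1})$, and Toda \cite{Toda} obtained the bound $p^{2n}$ at odd primes. The best bound at an odd prime is $p^n$. It was established by Selick \cite{Selick} for $n=1$, by Cohen, Moore and Neisendorfer \cite{CMN1, CMN2} for $p \geq 5$, and by Neisendorfer \cite{Ne3} for $p=3$. Gray \cite{Gray} had shown that elements of order $p^n$ occur.

Wickelgren and Williams \cite{WW} constructed the EHP sequence for the simplicial suspension in $\Aone$-algebraic topology. In this paper we prove the corresponding exponent theorems.

Let $k$ be a field of characteristic $0$ containing $\sqrt{-1}$. As in \cite{WW}, write $S^{d+q\alpha} = S^d \wedge \Gm^{\wedge q}$, and write $\pi_{i+j\alpha}$ for the associated $\Aone$-homotopy sheaves. We call $q$ and $j$ \emph{weights}. Put
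\[ T = \PP^1 \simeq S^{1+\alpha}, \qquad T^n = T^{\wedge n}, \qquad Y_n = \A^{n+1} - 0 \simeq \Gm \wedge T^n. \]
The complex realization of $Y_n$ is $S^{2n+1}$. Let $\widetilde Y_n$ be the fiber of the fundamental class $Y_n \to K(\Z(n+1), 2n+1)$ in motivic cohomology. Finally, set
\[ e(2) = 4, \qquad e(3) = 27, \qquad e(p) = p \quad \text{for primes } p \geq 5. \]

\begin{tm}\label{main}
Let $n \geq 1$ and let $p$ be a prime.
\begin{enumerate}
\item The sheaf $\Z_{(p)} \otimes \pi_{i+j\alpha}(Y_n)$ is annihilated by $e(p)^n$ for all $i>n$ and $j \geq n$.
\item Suppose that $k$ contains $\overline{\Q}$. Then $\Z_{(p)} \otimes \pi_{i+j\alpha}(\widetilde Y_n)$ is annihilated by $e(p)^n$ for all $i \geq 1$ and $j \geq 0$. In particular, $e(p)^n$ annihilates the $p$-primary torsion of $\pi_i(\A^{n+1}-0)$ for all $i \geq 2n+1$.
\item If $p \geq 5$, none of these statements holds with a smaller power of $p$.
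\end{enumerate}
\end{tm}

Over $\C$, for instance, the kernel and cokernel of the map from the homotopy sheaves of $\A^{n+1}-0$ to the motivic cohomology sheaves of weight $n+1$ are therefore killed $p$-locally by one integer, whatever the degree and whatever the variety on which they are evaluated.

\begin{co}\label{allspheres}
Suppose that $k$ contains $\overline \Q$. For every $d \geq 4$, $q \geq 1$ and prime $p$, a single power of $p$ annihilates the $p$-primary torsion of $\pi_i(S^{d+q\alpha})$ for all sufficiently large $i$.
\end{co}

The classical proofs descend along the double suspension from $S^{2n+1}$ to $S^1$, which has no higher homotopy. Simplicial desuspension cannot do this for $Y_n$. It preserves the weight, so it never reaches $\Gm$. One has to desuspend with respect to $\Gm$ as well. The next theorem converts the $\Gm$-desuspension that is needed into a simplicial one. Let $\Omega^\alpha$ denote the $\Gm$-loop space and $J$ the James construction.

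\begin{tm}\label{loop}
For every $n \geq 1$, the unit map $T^n \to \Omega^\alpha Y_n$ extends to an $\Aone$-weak equivalence
\[ \Omega\Sigma T^n \simeq J(T^n) \longrightarrow \Omega^\alpha(\A^{n+1}-0). \]
\end{tm}

No prime is inverted here. The case $n=1$, in which $Y_1 \simeq \SL_2$ is a group, is a theorem of Asok, Bachmann and Hopkins \cite{ABHW}.

Several other results are close to ours. Asok, Fasel and Hopkins \cite{AFH} showed that $\widetilde Y_n$ is rationally trivial. The $\PP^1$-Freudenthal theorem of \cite{ABHF} identifies the homotopy sheaves of $Y_n$ with stable ones in a finite range. Bachmann and Hopkins \cite{BH} construct a motivic Eilenberg--Moore spectral sequence and motivic versions of Toda's fibrations, and they study the homology of $\Omega^\alpha Y_n$ by means of the affine Grassmannian model of \cite{Ba}. We use the first and the last of these ideas. We know of no earlier bound, at any prime, on the torsion of $\pi_i(Y_n)$ that is independent of $i$.

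We now outline the proof. The main difficulty in Theorem \ref{loop} is to produce the map, because $\Omega^\alpha Y_n$ has no evident multiplication. There is a tautological map $\Gm \wedge J(T^n) \to J(Y_n)$, and by \cite{WW} the obstruction to compressing it into $Y_n$ is its James--Hopf invariant. This invariant is induced by the diagonal of $\Gm$, which represents $[-1] \in \KMW_1(k)$. A square root $\zeta$ of $-1$ satisfies $[-1] = 2[\zeta]$ and $[\zeta]^2 = 0$. The first relation lets us cancel the leading term of the obstruction with a commutator, and the second shows that no further terms arise. A homology calculation then shows that the resulting map is an equivalence.

Theorem \ref{loop} identifies $\pi_{i+(j+1)\alpha}(Y_n)$ with $\pi_{i+1+j\alpha}(\Sigma^2 Y_{n-1})$. We next show that $e(p)$ annihilates the cokernel of the simplicial double suspension. Here we follow the classical arguments: that of James at the prime $2$, and those of Cohen, Moore, Neisendorfer and Selick at odd primes. Singular homology is replaced by a mod $p$ reduction of the cellular $\Aone$-homology of Morel and Sawant \cite{MS}. Induction on $n$ gives part (1) of Theorem \ref{main}.

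Each step of the induction uses up one unit of weight, so weights below $n$ need another argument. We show that over $\overline\Q$ the groups in these weights are the topological ones, and that the groups over a larger field are direct sums, indexed by Milnor symbols, of groups over $\overline \Q$. The stable form of the first statement is due to Levine \cite{Le2}; see \cite{ABHS} for unstable comparison results and \cite{BBX} for stable formulas of the second kind. We deduce what we need from the stable case by a second application of Theorem \ref{loop}.

\subsection{Remark on the hypotheses}
Theorem \ref{loop} fails over $\mathbb{R}$. There it would give a retraction $\Gm \wedge J(T^n) \to \Gm \wedge T^n$, whose real realization $J(S^n) \to S^n$ would make $S^n$ an $H$-space. We have not proved part (2) of Theorem \ref{main} for fields that do not contain $\overline\Q$, and we do not claim that the bounds at $2$ and $3$ are optimal.

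\subsection{Organization}
Theorem \ref{main} and Corollary \ref{allspheres} are proved in Section \ref{sec:exponents}. Section \ref{sec:low} treats low weights. Sections \ref{sec:two} and \ref{sec:odd} bound the cokernel of the double suspension. Theorem \ref{loop} is proved in Section \ref{sec:loop}. Section \ref{sec:cell} develops the homology theory used in these arguments, and Section \ref{sec:overview} collects background.

\section{Background on \texorpdfstring{$\Aone$}{A1} homotopy theory}\label{sec:overview}

Spaces are pointed motivic spaces, and limits and colimits are homotopy limits and colimits. A \emph{group} is a loop space, and a \emph{spectrum} is an $S^1$-spectrum unless we say otherwise. A map is \emph{$c$-connected} if it is bijective on $\pi_i$ for $i<c$ and surjective on $\pi_c$. Extension of the base field commutes with the constructions we use, so until Section \ref{sec:low} we take $k = \Q(\zeta) \subset \C$, where $\zeta^2=-1$.

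\subsection{Spheres}
The following facts are due to Morel \cite{Morel}; see also \cite{AWW}. The $\Aone$-localization functor preserves connectivity, and it preserves fiber sequences with simply connected base. For connected $Z$, the sheaf $\pi_{i+j\alpha}Z$ is the $j$-fold contraction of $\pi_i Z$, so $\Omega^\alpha$ preserves connectivity. The sections of a higher homotopy sheaf over a connected smooth scheme inject into its sections over the function field. Exponents may therefore be checked on fields.

If $d \geq 2$ and $q \geq 1$, or if $(d,q) = (1,2)$, then $\pi_{d+j\alpha} S^{d+q\alpha} = \KMW_{q-j}$. Composition and smash product correspond, up to sign, to multiplication. Since $\langle -1 \rangle = 1$, the Witt sheaf is annihilated by $2$, and the swap map of $S^{d+q\alpha} \wedge S^{d+q\alpha}$ has degree $(-1)^{d+q}$. We call $S^{d+q\alpha}$ \emph{odd} or \emph{even} according to the parity of $d+q$. Outside Section \ref{sec:cell}, a motivic sphere is understood to have $d,q \geq 1$.

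In Milnor--Witt $K$-theory one has $[t][t] = [-1][t]$ and $[t^2] = (1+\langle -1\rangle)[t]$. Let $\rho: S^0 \to \Gm$ be the point $-1$. The first relation says that the diagonal $\Gm \to \Gm \wedge \Gm$ becomes homotopic to $\rho \wedge 1$ after one suspension. The two relations give $[-1] = 2[\zeta]$ and $[\zeta]^2 = [-1][\zeta] = 2[\zeta]^2$. Hence
\begin{equation}\label{zeta}
[-1] = 2[\zeta], \qquad [\zeta]^2 = 0, \qquad [-1][\zeta] = 0.
\end{equation}

\subsection{Localization and realization}
Nilpotent spaces can be localized at a prime $p$. Localization tensors the higher homotopy sheaves with $\Z_{(p)}$ and preserves fiber sequences of connected nilpotent spaces. Connected $H$-spaces, the space $T$, and connected fibers of maps of nilpotent spaces are nilpotent \cite{AFH}. We use the following \emph{Whitehead theorem} \cite{ABHW, AFH}: a map $f$ of nilpotent spaces is an equivalence, or a $p$-local equivalence, if $\ssp f$ is one.

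Complex realization $\re$ preserves colimits and finite products. It therefore preserves fiber sequences with connected base, since the total space of such a sequence is the homotopy orbit space for the action of the loops of the base on the fiber. It follows that $\re$ commutes with $\Omega$ on connected spaces and with $\Omega^\infty$ on connected spectra. Realizing the evaluation map gives a natural map $\kappa: \re \Omega^\alpha Z \to \Omega \re Z$.

\subsection{The James construction}
For connected $Z$ there are natural equivalences $JZ \simeq \Omega\Sigma Z$ and $\Sigma JZ \simeq \bigvee_{m \geq 1} \Sigma Z^{\wedge m}$ \cite[Section 5]{WW}. A map from $Z$ to a group extends to an $H$-map on $JZ$. The extension is unique up to homotopy, because $\Sigma JZ$ is a retract of $\bigvee_m \Sigma Z^{\times m}$. Write $E: Z \to JZ$ for the inclusion and $H_m: JZ \to J(Z^{\wedge m})$ for the James--Hopf maps, which are natural in $Z$. The map $H = H_2$ sends $z_1 \cdots z_m$ to the lexicographically ordered product of the $z_a \wedge z_b$ with $a<b$.

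\begin{tm}[Wickelgren--Williams {\cite[Corollary 1.4]{WW}}]\label{EHP}
Let $X = S^{d+q\alpha}$ with $d \geq 2$. Then
\[ X \xrightarrow{E} JX \xrightarrow{H} J(X \wedge X) \]
is a $2$-local fiber sequence. If $X$ is odd, it is a fiber sequence without localization.
\end{tm}

Whitehead products and the Hilton--Milnor theorem are obtained from their classical versions by working sectionwise; see \cite{AWW} for the former. For a sphere $X$, the commutator $\gamma: X \wedge X \to JX$ is adjoint to the Whitehead square $w = [\iota, \iota]$ of the identity $\iota$ of $\Sigma X$. Stably $\gamma$ is given by $xy - yx$, so
\begin{equation}\label{Hw}
H\gamma \simeq (1 - (-1)^{d+q})\,E.
\end{equation}
The swap map takes $\gamma$ to its inverse, so $2w = 0$ when $X$ is even. A simply connected odd sphere is therefore an $H$-space after localization at an odd prime. On such a localized sphere, the map of degree $m$ loops to the $m$th power map.

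\section{Cellular homology}\label{sec:cell}

Fix a prime $p$. In this section spectra are localized at $p$, and $\rH_*$ denotes singular homology with coefficients in $\F_p$.

A \emph{$d$-cell} is a spectrum $S^{d+q\alpha}$ with $q \geq 0$. Its endomorphism ring is $\Z_{(p)}$ or $\GW(k) \otimes \Z_{(p)}$. Both rings are local, since the fundamental ideal of $\GW(k)$ is nilpotent, and the residue map is the degree of the realization modulo $p$. A map between finite wedges of $d$-cells that is zero on $\rH_* \re$ therefore lies in the radical of the additive category of such wedges. Consequently, a map that is invertible on $\rH_* \re$ is an equivalence.

\begin{df}
A spectrum $M$ has \emph{finite type} if $M = \operatorname{colim} M_d$, where $M_d = 0$ for $d \ll 0$ and $M_d/M_{d-1}$ is a finite wedge of $d$-cells. Its \emph{cellular homology} $\HC_{d,q}(M)$ is the homology of the complex
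\[ C_{d,q} = \rH_{d+q}(\re(M_d/M_{d-1})), \qquad \partial: C_{d,q} \to C_{d-1,q}. \]
We apply these terms to a space $Z$ by way of $\ssp Z_+$.
\end{df}

A map from a $d$-cell to a $d$-connected spectrum is null. Maps and homotopies can therefore be made cellular, and the usual arguments for CW complexes apply. Thus $\HC$ is a functor independent of the filtration. Cofibers and smash products of spectra of finite type have finite type, cofiber sequences give long exact sequences, and there is a K\"unneth isomorphism, with signs determined by the total degree $d+q$. Using $\Z_{(p)}$-coefficients in $C_{d,q}$ gives Bockstein operations.

\begin{lm}\label{minimal}
\begin{enumerate}
\item A spectrum of finite type has a cell structure with one cell for each element of a basis of $\HC$. In particular, a map of spectra of finite type that is an isomorphism on $\HC$ is an equivalence.
\item Suppose that, for each $N$, the Postnikov truncation $\tau_{\leq N} M$ is that of a spectrum of finite type. Then $M$ has finite type.
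\end{enumerate}
\end{lm}

\begin{proof}
(1) Work upward from the lowest cells. Choose a maximal invertible minor of $\partial: C_{d+1,*} \to C_{d,*}$. The corresponding component of the attaching map is an equivalence. Remove the $d$-cells of this minor from $M_d$. The quotient of $M_{d+1}$ by what remains is again a wedge of $(d+1)$-cells, and the new differential vanishes by maximality.

(2) A structure as in (1) on an $N$-connected spectrum has no cells of dimension at most $N$, because the inclusion of its $N$-skeleton is null. Choose $M'$ of finite type with $\tau_{\leq N} M' \simeq \tau_{\leq N} M$. Its $N$-skeleton maps to $M$ with $N$-connected cofiber, and this cofiber again satisfies the hypothesis. Repeating the construction with $N+1, N+2, \dots$ produces the filtration.
\end{proof}

The skeletal filtration gives a natural spectral sequence from $\HC(M)$ to $\rH_*(\re M)$. Hence
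\[ \dim \rH_m(\re M) \leq \sum_{d+q=m} \dim \HC_{d,q}(M) < \infty. \]
Call $M$ \emph{tight} if equality holds for all $m$. In that case $\HC(M)$ is the associated graded of a natural filtration of $\rH_*(\re M)$. Suppose that $\HC(M)$ is supported in bidegrees with $q-d \in \{0,1\}$, or in the multiples of one bidegree of total degree at least $2$. Then $M$ is tight for degree reasons, and each total degree contains at most one bidegree of the support. For spectra with such a support we identify $\HC$ with $\rH_* \re$.

\begin{lm}[cf.\ \cite{BH}]\label{EM}
Let $\Phi \to Z \to B$ be a fiber sequence in which $B$ is simply connected and $Z$ and $B$ have finite type. Then $\Phi$ has finite type, and there is a convergent spectral sequence
\[ \operatorname{Cotor}^{\HC(B)}(\HC(Z), \F_p) \Rightarrow \HC(\Phi). \]
\end{lm}

\begin{proof}
The connected group $G = \Omega B$ acts on $M^0 = \ssp \Phi_+$ with homotopy orbits $\ssp Z_+$. Let $M^{s+1}$ be the fiber of the equivariant map $M^s \to (M^s)_{hG}$, where the target has the trivial action. By the bar filtration, $M^s$ is $(s-1)$-connected. By induction, $(M^s)_{hG} \simeq \ssp Z_+ \wedge (\Sigma^{-1}B)^{\wedge s}$. Thus each $M^0/M^s$ has finite type, and so does $M^0$ by Lemma \ref{minimal}. The $E^1$-page of the resulting spectral sequence is the cobar complex.
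\end{proof}

\begin{co}[cf.\ \cite{ABHW}]\label{EHPlow}
The sequence of Theorem \ref{EHP} is also a $2$-local fiber sequence for $X = T$ and for $X = \SL_2$.
\end{co}

\begin{proof}
Take $p=2$. The cellular homology of $JX$ and of $J(X \wedge X)$ is that of their realizations. By James's classical calculation, the dual of $\HC(JX)$ is free over the dual of $\HC(J(X\wedge X))$ on $1$ and the bottom class. By Lemma \ref{EM}, the map from $X$ to the fiber of $H$ is an isomorphism on $\HC$. Both spaces are nilpotent, so the Whitehead theorem applies.
\end{proof}

\section{The \texorpdfstring{$\Gm$}{Gm}-loop space of punctured affine space}\label{sec:loop}

\subsection{Construction of the map}

\begin{pr}\label{extension}
The unit map $T^n \to \Omega^\alpha Y_n$ extends over $J(T^n)$.
\end{pr}

\begin{proof}
If $n=1$ the target is a group, so assume $n \geq 2$. Put
\[ X = T^n, \qquad Y = \Gm \wedge X, \qquad B = \Gm \wedge X \wedge X, \qquad K = \Gm \wedge JX. \]
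We must extend the identity of $Y$ to a map $K \to Y$. The sphere $Y$ is odd, and $E: Y \to JY$ is an isomorphism on $\pi_n$. By Theorem \ref{EHP}, it suffices to find $f: K \to JY$ such that $f|_Y \simeq E$ and $Hf$ is null.

Define maps of presheaves $\phi: K \to JY$ and $\psi: K \to JB$ by
\[ \phi(t \wedge x_1 \cdots x_m) = (t \wedge x_1) \cdots (t \wedge x_m), \qquad \psi(t \wedge x_1 \cdots x_m) = \prod_{i<j} (t \wedge x_i \wedge x_j). \]
Then $H\phi = J(\Delta)\psi$, where $\Delta: B \to Y \wedge Y$ is induced by the diagonal of $\Gm$. The class of $\Delta$ in $[B, Y \wedge Y] = \KMW_1(k)$ is $\pm[-1]$. By \eqref{zeta}, there is a map $a: B \to Y \wedge Y$, of class $\pm[\zeta]$, such that
\[ \Delta \simeq 2a, \qquad a \wedge a \simeq *, \qquad \rho \wedge a \simeq *. \]
Let $\hat\gamma: J(Y \wedge Y) \to JY$ be the $H$-map extending the commutator, and put $b = \hat\gamma J(a): JB \to JY$.

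The deviation of $H$ from being an $H$-map factors through $JY \wedge JY$, and its target is a loop space. For maps $g_1, g_2: Z \to JY$ we therefore have
\begin{equation}\label{additive}
H(g_1 \cdot g_2) \simeq Hg_1 \cdot Hg_2 \quad \text{if the suspension of } Z \to Z \wedge Z \xrightarrow{g_1 \wedge g_2} JY \wedge JY \text{ is null.}
\end{equation}
We apply this criterion twice.

First take $Z = JB \times JB$, and let $g_1, g_2$ be the composites of $b$ with the projections. The map in \eqref{additive} factors through $J(a) \wedge J(a)$. By the natural James splitting, the suspension of $J(a) \wedge J(a)$ is a wedge of maps $\Sigma a^{\wedge m}$ with $m \geq 2$, and so is null. Thus $Hb$ is an $H$-map. By \eqref{Hw}, its restriction to $B$ is $H\gamma a \simeq 2Ea \simeq E\Delta$. Uniqueness of multiplicative extensions gives $Hb \simeq J(\Delta)$. The map $g = b\psi$ therefore satisfies $Hg \simeq H\phi$.

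Next take $Z = K$ and $g_2 = g$, and let $g_1$ be arbitrary. After one suspension, the diagonal of $\Gm$ may be replaced by $\rho \wedge 1$. The suspension of the map in \eqref{additive} then factors through
\[ \Sigma(\rho \wedge 1 \wedge J(a)): \Sigma(S^0 \wedge JX \wedge JB) \to \Sigma(\Gm \wedge JX \wedge J(Y \wedge Y)). \]
This is a wedge of the maps $\Sigma(\rho \wedge 1 \wedge a^{\wedge m})$ with $m \geq 1$, and so is null. Hence $H(g_1 \cdot g) \simeq Hg_1 \cdot Hg$ for every $g_1$.

Now put $f = \phi \cdot g^{-1}$. Then $H\phi \simeq Hf \cdot Hg \simeq Hf \cdot H\phi$, so $Hf$ is null. Since $\psi$ is constant on $Y$, we have $f|_Y \simeq E$.
\end{proof}

\subsection{The equivalence}

The method of the next lemma comes from \cite{Ba, ABHW}; compare also \cite{BH}.

\begin{lm}\label{grassmannian}
For every prime $p$, the space $\Omega^\alpha Y_n$ has finite type, its cellular homology lies in bidegrees $(d,d)$, and $\kappa: \re \Omega^\alpha Y_n \to \Omega S^{2n+1}$ is an isomorphism on $\rH_*$.
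\end{lm}

\begin{proof}
Bachmann \cite{Ba} identifies $\Omega^\alpha \SL_m$ with the presheaf on smooth schemes represented by the affine Grassmannian. This is a union of projective varieties $\mathrm{Gr}_d$ such that $\mathrm{Gr}_d - \mathrm{Gr}_{d-1}$ is a finite disjoint union of copies of $\A^d$. Thus $\mathrm{Gr}_d/\mathrm{Gr}_{d-1}$ has the same cdh-sheafification as a wedge of copies of $\PP^d/\PP^{d-1}$. In characteristic $0$, a cdh-local isomorphism restricts on smooth schemes to a map that is an $\Aone$-equivalence after one suspension \cite{Vcdh}. So $\Omega^\alpha \SL_m$ has finite type, with one cell $T^d$ for each Schubert cell of dimension $d$.

The complex affine Grassmannian is equivalent to $\Omega SU(m)$ \cite[Chapter 8]{PS}, so $\re \Omega^\alpha \SL_m$ and $\Omega SU(m)$ have the same Betti numbers. The ring $\rH_*(\Omega SU(m)) = \F_p[b_1, \dots, b_{m-1}]$ is generated by the image of Bott's map from $\C\PP^{m-1}$ \cite{Bott}. That map factors through $\kappa$, since it is obtained by realizing
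\[ \epsilon \mapsto (t\epsilon + 1 - \epsilon)(t\epsilon_0 + 1 - \epsilon_0)^{-1} \]
on the variety of idempotent matrices of rank one. The ring map $\kappa_*$ is therefore surjective, and hence bijective. Thus $\HC(\Omega^\alpha\SL_m) = \F_p[b_1, \dots, b_{m-1}]$, with $b_i$ in bidegree $(i,i)$.

Apply $\Omega^\alpha$ to the principal fiber sequence $\SL_n \to \SL_{n+1} \to Y_n$. Since $\Omega^\alpha Y_n$ is connected, it is the bar construction for the action of $\Omega^\alpha \SL_n$ on $\Omega^\alpha \SL_{n+1}$. It has finite type by Lemma \ref{minimal}, and the bar spectral sequence collapses to $\F_p[b_n]$. The last assertion follows by comparison with the corresponding bar construction for $\Omega S^{2n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loop}]
Let $f: J(T^n) \to \Omega^\alpha Y_n$ be given by Proposition \ref{extension}. The self-map $\kappa \circ \re f$ of $\Omega S^{2n+1}$ has degree one on the bottom cell. It is an equivalence, because the integral cohomology of $\Omega S^{2n+1}$ is a divided power algebra. By Lemma \ref{grassmannian}, $f$ is an isomorphism on $\HC$ for every $p$. So $\ssp f$ is an equivalence at every prime, and hence an equivalence. Both spaces are simply connected if $n \geq 2$, and are connected $H$-spaces if $n=1$. The Whitehead theorem completes the proof.
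\end{proof}

The proof also shows that $\kappa$ is an equivalence for $Y_n$.

\section{The double suspension at the prime 2}\label{sec:two}

In this section spaces are localized at $2$. Here and in Section \ref{sec:odd}, $\pi(Z)$ stands for the collection of groups $\pi_{i+j\alpha}(Z)(F)$, where $F$ is a field over $k$, $i \geq 2$ and $j \geq 0$. Its elements are maps from spheres, defined over $F$. We write $E$ and $H$ also for the homomorphisms of the EHP sequence. By naturality, $H(\Sigma f \circ x) = \Sigma(f \wedge f) \circ H(x)$.

\begin{lm}\label{james}
Let $X$ be an even sphere that is simply connected or equal to $T$, and let $w$ be the Whitehead square of $\Sigma X$. Let $x \in \pi(\Sigma X)$.
\begin{enumerate}
\item $x + (-\iota) \circ x = w \circ z$ for some $z$.
\item $2x$ is in the image of $E$.
\item $2(w \circ z) = 0$ for every $z$.
\end{enumerate}
\end{lm}

\begin{proof}
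By \eqref{Hw} we have $H(w) = 0$, so $w = \Sigma w'$ by Theorem \ref{EHP} and Corollary \ref{EHPlow}. The map $\Sigma(w' \wedge w')$ factors through $w \wedge 1_{X \wedge X}$. It is null, because $\Sigma w$ is null and $X$ is a suspension.

(1) Expand $0 = (\iota + (-\iota)) \circ x$ by the Hilton--Milnor theorem. This expresses $x + (-\iota) \circ x$ as a finite sum of composites $\omega \circ z_\omega$, where each $\omega$ is an iterated Whitehead product in $\pm\iota$ of length at least $2$. The formula $[\Sigma f, \Sigma g] = w \circ \Sigma(f \wedge g)$ shows inductively that each $\omega$ is a suspension and factors through $w$.

(2) We have $H(w \circ z) = \Sigma(w' \wedge w') \circ H(z) = 0$. Also $-\iota = \Sigma\nu$, where $\nu$ has degree $-1$ and $\nu \wedge \nu$ is the identity. Hence $H((-\iota) \circ x) = H(x)$. Now (1) gives $H(2x) = 0$.

(3) Let $w_1$ be the Whitehead square of $\Sigma X \wedge X$. By (1) for $X \wedge X$, we have $z + (-\iota) \circ z = w_1 \circ z'$. Compose with $w$, and use $w \circ (-\iota) = -w = w$ and $w \circ w_1 = [w,w] = w \circ \Sigma(w' \wedge w') = 0$.
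\end{proof}

\begin{pr}\label{double2}
Let $A = S^{d+q\alpha}$ be an odd sphere that is simply connected or equal to $\SL_2$. The cokernel of $E^2: \pi(A) \to \pi(\Omega^2\Sigma^2 A)$ is annihilated by $4$. If $d \geq 3$ or $A = \Sigma T$, the kernel is annihilated by $8$.
\end{pr}

\begin{proof}
Let $x \in \pi(\Sigma^2 A)$. By Lemma \ref{james}, $2x = Ey$ with $y \in \pi(\Sigma A)$. The map $-\iota$ of $\Sigma A$ is a suspension, so $H((-\iota) \circ y) = H(y)$ as above. Thus $y - (-\iota) \circ y = Ez$ for some $z$. On a suspended element, $-\iota$ acts by $-1$. Therefore $E^2 z = 2Ey = 4x$.

For the second assertion, note that the kernel of $E$ is the image of the connecting map in the EHP sequence. By naturality, its elements are fixed by $-\iota$. If $E^2 z = 0$, then $-\iota$ acts on $Ez$ both by $1$ and by $-1$, so $E(2z) = 0$. Then $2z$ is fixed by $-\iota$. Parts (1) and (3) of Lemma \ref{james}, applied to the desuspension of $A$, give $8z = 0$.
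\end{proof}

\begin{pr}\label{base2}
The groups $\pi(JT)$ are annihilated by $4$.
\end{pr}

\begin{proof}
The Hopf map $\eta: \SL_2 \simeq \A^2 - 0 \to T$ is a $\Gm$-torsor, so it is an isomorphism on $\pi$. By Lemma \ref{james}, for $x \in \pi(JT)$ we may write $2x = E\eta \circ y$ with $y \in \pi(\SL_2)$. The class $E\eta$ lies in $\KMW_{-1}(k) = W(k)$, so $2E\eta = 0$. Since $\SL_2$ is a group, $2y = (2\iota) \circ y$. Hence $4x = (2E\eta) \circ y = 0$.
\end{proof}

\section{The double suspension at odd primes}\label{sec:odd}

In this section spaces are localized at an odd prime $p$. Put $r = 1$ if $p \geq 5$ and $r = 2$ if $p = 3$. Write $P^m(p^s) = S^{m-1} \cup_{p^s} e^m$ and $P^m = P^m(p^r)$.

\subsection{Samelson products}

Fix $q \geq 1$. For a group $\Gamma$, let $\g(\Gamma)$ consist of the homotopy classes of maps $P^m \wedge \Gm^{\wedge \ell q} \to \Gamma$ with $m \geq 2$ and $\ell \geq 1$. Such a class has \emph{length} $\ell$ and \emph{degree} $m + \ell q$. The Bockstein $\beta$ is defined as in topology. The bracket of classes of types $(m, \ell)$ and $(m', \ell')$ is their commutator, precomposed with the coproduct $P^{m+m'} \to P^m \wedge P^{m'}$ and multiplied by $(-1)^{\ell q m'}$. Brackets with an integral class are formed in the same way, without the coproduct. The Hurewicz map to $\HC(\Gamma)$, given by the top cell, takes brackets to graded commutators.

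The bracket is antisymmetric and satisfies the Jacobi identity, and $\beta$ is a derivation, all with signs determined by the degree. Indeed, the classical proofs \cite{CMN1, NeBook} have three ingredients: identities among commutators in a group, the vanishing of the reduced diagonal of $P^m$, and the fact that the coproduct is cocommutative, coassociative and compatible with $\beta$. The only new feature is that factors $\Gm$ are permuted, and a permutation acts by its sign. The properties of the coproduct hold stably because $p^r$ is odd and different from $3$ \cite{Oka}. We assert and use them only in the stable range: cocommutativity in total dimension at least $6$, coassociativity in total dimension at least $8$, and compatibility with $\beta$ for $m + m' \geq 5$.

Let $Z \to B$ be a map with fiber $\Phi$, and let $i: \Omega\Phi \to \Omega Z$ be the induced map. The group $\Omega(Z \times_B Z)$ is a split extension of the diagonal copy of $\Omega Z$ by the first copy of $\Omega\Phi$. Its brackets define a natural action of $\g(\Omega Z)$ on $\g(\Omega\Phi)$. The two copies of $\Omega\Phi$ commute, so
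\begin{equation}\label{crossed}
[i(a), b] = [a,b] \qquad \text{for } a, b \in \g(\Omega\Phi).
\end{equation}
In particular, the kernel of $i$ on $\g$ is central. If $Z \to B$ is a principal fibration, then $Z \times_B Z \simeq Z \times \Phi$ and the action is zero.

\subsection{The fiber of the pinch map}

Let $A = S^{d+q\alpha}$ be an odd sphere that is simply connected or equal to $\SL_2$. Put $S = \Sigma^2 A$ and $P = P^{d+1} \wedge \Gm^{\wedge q}$. Let $S\{p^r\}$ be the fiber of the self-map of $S$ of degree $p^r$. The cofiber sequence
\[ \Sigma A \to \Sigma P \to S \xrightarrow{p^r} S \]
gives a lift $\Sigma P \to S\{p^r\}$ of the pinch map. Define groups
\[ G = \Omega\Sigma P, \qquad N = \operatorname{fib}(G \to \Omega S), \qquad N' = \operatorname{fib}(G \to \Omega S\{p^r\}). \]
There are fiber sequences of groups
\[ \Omega^2 S \xrightarrow{\partial} N \to G, \qquad N' \to N \xrightarrow{\chi} \Omega^2 S. \]
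Let $v: P \to G$ be the inclusion and let $u: A \to N$ be the canonical lift of its restriction to the bottom cell. Up to sign,
\begin{equation}\label{composites}
\chi\partial \simeq p^r, \qquad \chi u \simeq E^2, \qquad \partial E^2 \simeq p^r u.
\end{equation}

The algebra $\HC(G)$ is the tensor algebra on primitive classes $u$ and $v$, of odd and even degree respectively, and its $r$th Bockstein is given by $\beta v = u$. It is the enveloping algebra $UL$ of the free graded Lie algebra $L$ on $u$ and $v$. Let $L^0 \subset L$ be the ideal generated by $u$. By the Poincar\'e--Birkhoff--Witt theorem, $UL$ is cofree over $\HC(\Omega S) = \F_p[v]$. Lemma \ref{EM} therefore shows that $N$ has finite type and that
\[ \HC(N) = UL^0 \subset \HC(G). \]
The realizations of $N$ and $G$ have the same homology. Put $x_m = \operatorname{ad}(v)^{m-1}(u)$ and, for $s \geq 1$,
\[ \tau_s = x_{p^s}, \qquad \sigma_s = \frac12 \sum_{0<a<p^s} \frac1p \binom{p^s}{a} [x_a, x_{p^s-a}]. \]

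We quote two results of Cohen, Moore and Neisendorfer \cite{CMN1}; see also \cite[Chapters 9 and 11]{NeBook}.
\begin{itemize}
\item[(A)] There is a subspace $V \subset L^0$, with a basis consisting of pairs $x, \beta x$, such that multiplication
\[ \Lambda(u) \otimes \bigotimes_{s \geq 1} \big(\F_p[\sigma_s] \otimes \Lambda(\tau_s)\big) \otimes \Big(\bigoplus_{m \geq 0} V^{\otimes m}\Big) \to UL^0 \]
is an isomorphism of vector spaces.
\item[(B)] In the homology Bockstein spectral sequence of the topological space $\re N$, one has $\beta\tau_s = 0$, and the $(r+1)$st Bockstein of $\tau_s$ is a nonzero multiple of the class of $\sigma_s$.
\end{itemize}
In (A), $V$ generates the intersection of a chain $L^0 \supset L^1 \supset \cdots$ of differential Lie algebras. The successive terms are kernels of maps onto the abelian algebras spanned by $u$ and by $\tau_s, \sigma_s$, and any choice of such maps fixing these classes will serve. Replacing each map by its homogeneous component, we may take the basis of $V$ to be homogeneous in length as well as in degree.

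We use the notation $x_m$ also for the corresponding Samelson products in $G$.

\begin{lm}\label{lift}
There are classes $y_m \in \g(N')$, for $m \geq 2$, that map to $x_m$ and have the following property. If $m = p^s > 3$, then $\beta y_m$ is divisible by $p$. If $m = p = 3$, then the image of $\beta y_m$ in $\g(N)$ is divisible by $3$.
\end{lm}

\begin{proof}
The fibration $S\{p^r\} \to S$ is principal, so $\chi[v,u] = 0$. Choose a lift $y_2 \in \g(N')$ of $[v,u] \in \g(N)$, and put $y_{m+1} = [v, y_m]$. Define $z_{1,1} = \beta y_2$, and
\[ z_{a,b} = z_{b,a} = [x_a, y_b] \qquad (a \geq 1,\ b \geq 2). \]
This is consistent: if $a, b \geq 2$, then $[x_a, y_b] = [y_a, y_b] = [y_b, y_a] = [x_b, y_a]$, by \eqref{crossed} and because these classes have odd degree. The Jacobi identity gives
\[ [v, z_{a,b}] = z_{a+1,b} + z_{a,b+1} \qquad \text{for } (a,b) \neq (1,1). \]

Write $[v, z_{1,1}] = 2z_{1,2} + \epsilon$. The image of $\epsilon$ in $\g(N)$ is $[v,[u,u]] - 2[u,[v,u]] = 0$. Now $\Sigma P \times_{S\{p^r\}} \Sigma P$ is the fiber of the difference map $\Sigma P \times_S \Sigma P \to \Omega S$. Applying \eqref{crossed} to that map shows that $\epsilon$ is central in $\g(\Omega(\Sigma P \times_{S\{p^r\}} \Sigma P))$. So $[v, \epsilon] = 0$.

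Since $\beta$ is a derivation, $\beta y_{m+1} = z_{1,m} + [v, \beta y_m]$. Induction and Pascal's rule give
\[ \beta y_m = \frac12 \sum_{0<a<m} \binom{m}{a} z_{a,m-a} \quad (m \neq 3), \qquad \beta y_3 = 3z_{1,2} + \epsilon. \]
The lemma follows.
\end{proof}

\begin{pr}\label{doubleodd}
The cokernel of $E^2: \pi(A) \to \pi(\Omega^2\Sigma^2 A)$ is annihilated by $e(p)$, and the kernel by $p^r$.
\end{pr}

\begin{proof}
We realize the decomposition (A) by a product of spaces.

A class with $\Z/p^r$-coefficients whose Bockstein vanishes modulo $p$ is the reduction of a class with $\Z/p^{r+1}$-coefficients. So Lemma \ref{lift} gives maps
\[ \delta_s: P_s = P^{p^s(d+1)-1}(p^{r+1}) \wedge \Gm^{\wedge p^s q} \to N \]
that carry the top homology class to $\tau_s$. We choose them to factor through $N'$, except when $p^s = 3$. In that case the reduction of $\chi\delta_1$ modulo $9$ vanishes. Then $\chi\delta_1$ comes from a class with $\Z/3$-coefficients, and so is annihilated by $3$.

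By (B), $\re \delta_s$ carries the bottom class to $c\sigma_s + \beta t$, with $c \neq 0$ and $t \in UL^0$. The space $G$ is tight, and in each total degree its filtration is the filtration by length. The image of the bottom class in $\HC$ is therefore the component of $c\sigma_s + \beta t$ of length $p^s$. The corresponding component of $t$ contains $u$ exactly once, so it is a multiple of the cycle $\tau_s$. Thus $\delta_s$ carries the bottom class to $c\sigma_s$.

Let $Q_s \subset JP_s$ consist of the words in which every letter, except possibly the last, lies in the bottom sphere of $P_s$. It is simply connected, with two cells for each positive word length. The multiplicative extension of $\delta_s$ maps $\HC(Q_s)$ isomorphically onto the span of the monomials $\sigma_s^m$ and $\sigma_s^m\tau_s$.

In lengths at least $2$, the Lie algebra $L$ is spanned by the cycle $[u,u]$ and by the elements obtained from $[v,u]$ by bracketing repeatedly with $u$ and $v$. The latter are Hurewicz images of the same brackets applied to $y_2$. For each basis pair $x, \beta x$ of $V$, the class $x$ is therefore the Hurewicz image of an element of $\g(N')$, and the bottom cell of that element maps to $\beta x$. Let $R$ be the wedge of the sources of these elements. It is simply connected and of finite type, and the resulting map $R \to N' \to N$ identifies its reduced homology with $V$.

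Multiplication in $N$ now gives a map from the weak product,
\[ \Theta: A \times \prod_{s \geq 1} Q_s \times JR \to N. \]
By (A) it is an isomorphism on $\HC$. By Lemma \ref{minimal} and the Whitehead theorem it is an equivalence.

Since $\chi$ is a map of groups, $\chi\Theta$ is the product of its restrictions to the factors. It is $\pm E^2$ on $A$, and it is null on $JR$ and on $Q_s$ for $p^s>3$. When $p = 3$, its restriction to $Q_1$ has order dividing $3$, because $\Omega^2 S$ is homotopy commutative and multiplicative extensions are unique. Let $x \in \pi(\Omega^2 S)$ and decompose $\partial x$ by means of $\Theta$. By \eqref{composites}, $p^r x$ is in the image of $E^2$ if $p \geq 5$, and $3 \cdot 9x$ is in the image of $E^2$ if $p=3$.

Finally, \eqref{composites} shows that the self-map $\mathrm{pr}_A \Theta^{-1} \partial E^2$ of the $H$-space $A$ has degree $\pm p^r$. So $p^r$ annihilates the kernel of $E^2$.
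\end{proof}

\subsection{The James construction on the projective line}

The argument above does not apply to $A = \Gm$. For this case we adapt the retraction of Selick \cite{Selick}.

\begin{pr}\label{baseodd}
The groups $\pi(JT)$ are annihilated by $p$.
\end{pr}

\begin{proof}
Let $Z$ be the fiber of the $H$-map $JT \to B\Gm$ extending $\PP^1 \subset \PP^\infty$. This map induces $\KMW_1 \to \KM_1$ on $\pi_1$, which is a $p$-local isomorphism. So $Z$ is simply connected and $\pi(Z) = \pi(JT)$. Let $W$ be the fiber of the $p$th power map of $\Omega J(T^p)$. The homotopy groups of $W$ are homotopy groups with $\Z/p$-coefficients, and these are annihilated by $p$ since $p$ is odd. It suffices to show that $\Omega Z$ is a retract of $W$.

We first compute homology. The $\Gm$-torsor $Z \to JT$ is trivial over the open cell $\A^m$ of $(\PP^1)^m$. The James filtration therefore lifts to a filtration of $Z$ with quotients $T^m \wedge (\Gm)_+$. Hence $Z$ has finite type, with homology in bidegrees $(m,m)$ and $(m,m+1)$, and $\HC(Z) = \rH_*(\Omega S^3\langle 3\rangle)$. This coalgebra is dual to the tensor product of an exterior algebra and a divided power algebra, on generators of bidegrees $(p-1,p)$ and $(p,p)$. By Lemma \ref{minimal} and the Hurewicz theorem, the two lowest classes are carried by a map
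\[ \mu: P^p(p) \wedge \Gm^{\wedge p} \to Z. \]
The groups $\operatorname{Cotor}^{\HC(Z)}(\F_p, \F_p)$ have the same dimension in each total degree as
\[ \rH_*(\Omega^2 S^3\langle 3 \rangle) = \Lambda(a_1, a_2, \dots) \otimes \F_p[b_1, b_2, \dots], \qquad |a_s| = 2p^s - 1, \quad b_s = \beta a_s. \]
By Lemma \ref{EM}, $\Omega Z$ has finite type and is tight.

We next construct maps in both directions. Naturality of $H_p: JT \to J(T^p)$ for the self-map of $T$ of degree $p$ gives $p \cdot \Omega H_p \simeq p^p \cdot \Omega H_p$. Hence $p \cdot \Omega H_p$ is null, and $\Omega H_p$ gives a lift $f: \Omega Z \to W$.

By Theorem \ref{loop}, $JT \simeq \Omega\Omega^\alpha B\SL_2$. The bottom cell of $\mu$ is thus adjoint to a map $Y_p \to B\SL_2$ of order $p$. A nullhomotopy of its $p$th multiple gives a map $Y_p\{p\} \to \SL_2$. Apply $\Omega\Omega^\alpha$, and use Theorem \ref{loop} for $n=p$ and $n=1$. This gives a map $W \to \Omega JT$. Since $W$ is connected, it lands in the identity component, and we obtain $g: W \to \Omega Z$.

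The composite of $\mu$ with $Z \to JT \to J(T^p)$ is nonzero on the top homology class, as one sees on realizations. The two lowest homology classes of $W$ are joined by a Bockstein, as are those of $\Omega Z$. So $f$ is nonzero on the bottom class. By construction, $g$ carries the bottom cell of $W$ to that of $\Omega Z$. Hence $h = \re(gf)_*$ is nonzero on $b_1$.

We recall why this forces $h$ to be bijective. The primitives of $\rH_*(\Omega^2 S^3\langle 3\rangle)$ are spanned by the $a_s$ and the $b_s^{p^i}$, which lie in distinct degrees, and the dual Steenrod operations satisfy $\mathcal{P}^{p^i}_* b_{s+1}^{p^i} = \pm b_s^{p^{i+1}}$ \cite{CLM}. Suppose that $h$ has a kernel, and let $m$ be its lowest degree. After passing to an iterate, we may assume that $h$ is the identity below degree $m$. An element of the kernel in degree $m$ is primitive and is annihilated by the Steenrod operations, so it is a multiple of $b_1^{p^i}$ for some $i \geq 1$. Put $y = a_1 b_1^{p^i-1}$. Then $h(y) - y$ is primitive of degree $m+1$, and there are no nonzero primitives in that degree. Applying $\beta$ gives $h(b_1^{p^i}) = b_1^{p^i}$, a contradiction.

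A filtered automorphism of a finite-dimensional vector space is an automorphism of the associated graded. Since $\Omega Z$ is tight, $gf$ is an isomorphism on $\HC$, and therefore an equivalence.
\end{proof}

\section{Low weights}\label{sec:low}

In this section $k = \overline\Q \subset \C$. Fix a prime $p$ and a finitely generated field $F$ over $k$. Choose an ordered set of symbols $\lambda = (a_1, \dots, a_{|\lambda|})$, including the empty symbol, whose classes form a basis of $\KM_*(F)/p$. Their lengths are bounded by the transcendence degree of $F$. Each $\lambda$ is an $F$-point of $\Gm^{\wedge |\lambda|}$. For a spectrum $M$ and $j \geq 0$, evaluation at these points and realization give natural maps
\[ \theta: \bigoplus_\lambda (\Omega^{(j+|\lambda|)\alpha} M)(k) \to (\Omega^{j\alpha}M)(F), \qquad \varrho: (\Omega^{j\alpha}M)(k) \to \Omega^j \re M. \]
For a simply connected space $Z$, define $\varrho$ in the same way. Define $\theta$ for $Z$ by applying the formula to the group $\Omega Z$, with a weak product in place of the sum.

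\begin{df}
A bounded below spectrum is \emph{$(c,q)$-good} if, after $p$-completion, $\theta$ is $c$-connected for all $j \geq 0$ and $\varrho$ is $c$-connected for $0 \leq j \leq q$. For a simply connected space with $(q+1)$-connected realization we use the same definition, except that $\theta$ is required to be $(c-1)$-connected.
\end{df}

Only ordinary spectra and ordinary connected simple spaces are being completed here. For spectra, goodness can be tested modulo $p$. It is therefore preserved by colimits and extensions, and suspension raises $c$ by one. A simply connected spectrum $M$ with $(q+1)$-connected realization is $(c,q)$-good if and only if $\Omega^\infty M$ is. Both $\theta$ and $\varrho$ respect fiber sequences of simply connected spaces. If the fiber is $(c,q)$-good, then the total space is $(c,q)$-good if and only if the base is.

By the norm residue theorem \cite{VBK}, $\rH^a(F, \Z/p(b))$ is $\KM_a(F)/p \otimes \mu_p^{\otimes(b-a)}$ for $0 \leq a \leq b$, and is zero otherwise. So $\theta$ is a $p$-adic equivalence for motivic cohomology. The realization of $K(\Z(q), m)$ is $K(\Z, m)$, by \cite{VEM} for $m \geq 2q$ and by looping for $q+2 \leq m < 2q$, and $\varrho$ is the cycle class map. It follows that $K(\Z(q), m)$ is $(\infty, q)$-good for $m \geq q+2$.

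\begin{lm}\label{stablegood}
For each $c$, the spectrum $\ssp \Gm^{\wedge q}$ is $(c,q)$-good for all sufficiently large $q$.
\end{lm}

\begin{proof}
Let $M$ be the $S^1$-spectrum underlying the $\PP^1$-suspension spectrum of $\Gm^{\wedge q}$. We first show that $M$ is $(\infty,q)$-good. Levine \cite{Le2} proved that, over $k$, realization is an isomorphism on the weight $0$ stable homotopy groups with finite coefficients of any smooth scheme. Applied to powers of $\Gm$, this is the assertion about $\varrho$. Each slice of the sphere spectrum is a finite sum of shifts of motivic cohomology spectra with cyclic coefficients \cite{Le2, RSO}, and $\theta$ is a $p$-adic equivalence for these. Over $F$ and over $k$, a given homotopy group of the $t$-effective cover of the sphere spectrum vanishes for $t \gg 0$ \cite{Le1}. Only finitely many weights occur in $\theta$, so the assertion about $\theta$ follows.

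The map $T^q \to \Omega^\alpha Y_q$ is $(2q-1)$-connected by Theorem \ref{loop}, and so is $Y_q \to \Omega T^{q+1}$. Iterating, we see that the connectivity of $\ssp \Gm^{\wedge q} \to M$ tends to infinity with $q$. (This is also a case of \cite{ABHF}.)
\end{proof}

To pass between spaces and spectra we use the Goodwillie tower of the identity \cite{Goodwillie, Johnson}. Represent a simply connected space $Z$ by a presheaf with simply connected sections, apply the tower sectionwise, and $\Aone$-localize. By the results recalled in Section \ref{sec:overview}, we obtain a tower under $Z$ whose stages approximate $Z$ with connectivity tending to infinity. Its layers are
\begin{equation}\label{layers}
\Omega^\infty \big(\partial_m \wedge \ssp Z^{\wedge m}\big)_{h\Sigma_m} \qquad (m \geq 1),
\end{equation}
where $\partial_m$ is a finite wedge of spheres of dimension $1-m$. The first layer is $\Omega^\infty\ssp Z$.

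\begin{pr}\label{good}
The spectrum $\ssp \Gm^{\wedge q}$ is $(\infty, q)$-good for every $q \geq 2$.
\end{pr}

\begin{proof}
These spectra are $(-1,q)$-good, since the sources and targets of the relevant maps are connective. Suppose that $\ssp \Gm^{\wedge q}$ is $(c,q)$-good for all $q \geq 2$. We prove the same for $c+1$ by descending induction on $q$, starting from Lemma \ref{stablegood}.

Let $Z = S^{d+q\alpha}$ with $d, q \geq 2$. The spectrum in the $m$th layer of \eqref{layers} is a colimit of wedges of copies of $S^{m(d-1)+1+mq\alpha}$. Hence the fiber of $Z \to \Omega^\infty\ssp Z$ is $(c+2d-1, q)$-good.

Now let $q \geq 2$, and assume that $\ssp \Gm^{\wedge (q+1)}$ is $(c+1, q+1)$-good. Apply the preceding paragraph to $Y_q = S^{q+(q+1)\alpha}$. Since $2q-1 \geq q+1$, the space $Y_q$ is $(c+q+1, q+1)$-good. By Theorem \ref{loop}, and since $\kappa$ is an equivalence, looping $\theta$ and $\varrho$ for $\Sigma T^q$ in weight $j$ gives $\theta$ and $\varrho$ for $Y_q$ in weight $j+1$. So $\Sigma T^q = S^{q+1+q\alpha}$ is $(c+q+2, q)$-good. The fiber of $\Sigma T^q \to \Omega^\infty\ssp\Sigma T^q$ is $(c+2q+1, q)$-good, and therefore the base is $(c+q+2, q)$-good. This says that $\ssp \Gm^{\wedge q}$ is $(c+1, q)$-good.
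\end{proof}

\begin{co}\label{comparison}
Let $n \geq 1$ and $i \geq 1$. After tensoring with $\Z_{(p)}$, there are isomorphisms
\begin{align*}
\pi_{i+j\alpha}(\widetilde Y_n)(F) &\cong \bigoplus_\lambda \pi_{i+(j+|\lambda|)\alpha}(\widetilde Y_n)(k) && (j \geq 0), \\
\pi_{i+j\alpha}(\widetilde Y_n)(k) &\cong \pi_{i+j}(S^{2n+1}\langle 2n+1 \rangle) && (0 \leq j \leq n+1).
\end{align*}
\end{co}

\begin{proof}
Let $n \geq 2$. By Proposition \ref{good} and \eqref{layers}, $Y_n$ is $(\infty, n+1)$-good. The space $\widetilde Y_n$ is simply connected, because $\KMW_{n+1} \to \KM_{n+1}$ is surjective. As the fiber of a map of $(\infty, n+1)$-good spaces, it is $(\infty, n+1)$-good.

For $n=1$, the bar filtration builds $\ssp B\SL_2$ from the cells $T^{2m}$ with $m \geq 1$. So $B\SL_2$ is $(\infty, 2)$-good. The same then holds for the fiber of $c_2: B\SL_2 \to K(\Z(2), 4)$, whose loop space is $\widetilde Y_1$.

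Over a field that is not formally real, $Y_n \to K(\Z(n+1), 2n+1)$ is a rational equivalence \cite{AFH}. The maps $\theta$ and $\varrho$ in question are therefore $p$-adic equivalences between connected simple spaces with torsion homotopy groups. Such maps are $p$-local equivalences.
\end{proof}

\section{The exponent theorems}\label{sec:exponents}

\begin{proof}[Proof of Theorem \ref{main}]
We localize at $p$ and evaluate all sheaves on a field.

(1) We use induction on $n$. Since $\Sigma T^n = \Sigma^2 Y_{n-1}$, Theorem \ref{loop} gives
\[ \pi_{i+j\alpha}(Y_n) \cong \pi_{i+(j-1)\alpha}(JT^n) \cong \pi_{(i-1)+(j-1)\alpha}(\Omega^2\Sigma^2 Y_{n-1}). \]
For $n=1$ the claim is Propositions \ref{base2} and \ref{baseodd}. For $n \geq 2$, Propositions \ref{double2} and \ref{doubleodd} show that $e(p)$ times this group lies in the image of $\pi_{(i-1)+(j-1)\alpha}(Y_{n-1})$. As $i-1 > n-1$ and $j-1 \geq n-1$, the latter group is annihilated by $e(p)^{n-1}$.

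(2) By base change and continuity, it suffices to treat fields $F$ finitely generated over $\overline\Q$. By the first isomorphism of Corollary \ref{comparison}, it then suffices to treat $F = \overline\Q$, in all weights $j$.

If $j<n$, apply the second isomorphism of Corollary \ref{comparison}. The classical theorems \cite{James, CMN2, Ne3} say that the $p$-local homotopy groups of $S^{2n+1}\langle 2n+1\rangle$ are annihilated by $4^n$ if $p=2$ and by $p^n$ if $p$ is odd.

If $j \geq n$, then $\pi_{i+j\alpha} K(\Z(n+1), 2n+1)$ is motivic cohomology of weight at most $1$, and it vanishes unless $i=n$. For $i>n$ we therefore have $\pi_{i+j\alpha}(\widetilde Y_n) = \pi_{i+j\alpha}(Y_n)$, and (1) applies. For $i=n$ the group is the kernel of $\KMW_{n+1-j} \to \KM_{n+1-j}$, which embeds in the Witt group and is annihilated by $2$. For $i<n$ it vanishes.

For the last assertion of (2), use the exact sequence
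\[ \pi_i(\widetilde Y_n)(F) \to \pi_i(Y_n)(F) \to \rH^{2n+1-i}(F, \Z(n+1)). \]
The group on the right is torsion free for $i \geq 2n+1$, because motivic cohomology with finite coefficients vanishes in negative degrees.

(3) By Gray \cite{Gray}, some $\pi_m(S^{2n+1})$ with $m>2n+1$ contains an element of order $p^n$. Let $F$ be any field containing $\overline\Q$, and let $j=0$ or $j=n$. By Corollary \ref{comparison} and continuity, $\pi_{(m-j)+j\alpha}(\widetilde Y_n)(F)$ contains an element of order $p^n$. This group injects into $\pi_{(m-j)+j\alpha}(Y_n)(F)$. Indeed, the kernel has finite exponent by (2), and it is a quotient of a motivic cohomology group of negative degree, which is divisible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{allspheres}]
We again localize at $p$ and evaluate on fields. Say that a space is \emph{bounded} if one power of $p$ annihilates the torsion of its groups $\pi_i$ for all large $i$. The sphere $\Sigma T^q$ is bounded by Theorem \ref{main}, because $\pi_{i+1}(\Sigma T^q)$ is the contraction of $\pi_i(Y_q)$.

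Every odd sphere $S^{d+q\alpha}$ with $d \geq 3$ is joined to $\Sigma T^q$ by a finite chain of double suspensions. By Propositions \ref{double2} and \ref{doubleodd}, each of these has kernel and cokernel of exponent independent of $i$. So these odd spheres are bounded.

An even sphere with $d \geq 4$ has the form $\Sigma A$, where $A$ is such an odd sphere. Theorem \ref{EHP} gives exact sequences
\[ \pi_{i-1}(A) \xrightarrow{E} \pi_i(\Sigma A) \xrightarrow{H} \pi_i(\Sigma A \wedge A). \]
The spheres $A$ and $\Sigma A \wedge A$ are bounded, and $\ker E \subset \ker E^2$ is torsion. A fixed multiple of any torsion class in the middle group is therefore the suspension of a torsion class, and $\Sigma A$ is bounded.
\end{proof}

\end{document}
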